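# Two-source extractors with exponentially small error for every constant entropy rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every constant $\delta>0$, we construct a polynomial-time extractor for two independent $n$-bit sources of min-entropy $\delta n$. It outputs $\Omega(n)$ bits, has error $2^{-\Omega(n)}$, and is strong in both sources. The construction also handles some sublinear entropies. As a consequence, two-round privacy amplification against an active adversary achieves asymptotically optimal security and entropy loss when the shared secret and both parties' local randomness have arbitrarily small constant entropy rate.

## 1. Introduction

The source paper [Li10] asks whether privacy amplification is possible with weak local randomness. It observes that a strong, low-error two-source extractor solves the problem. For local entropy rate above $1/2$, it uses Raz's extractor. For arbitrary constant rate no such extractor was available, and the paper obtains only inverse-polynomial error. Constructing that extractor has been a central open problem in pseudorandomness.

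### Previous results

The best unconditional polynomial-time constructions I know are the following. I could not run a literature search.

| Work | Min-entropies | Error |
|---|---|---|
| Chor–Goldreich [CG88] | both $(1/2+\gamma)n$ | $2^{-\Omega(n)}$ |
| Raz [Raz05] | $(1/2+\gamma)n$ and $k\ge C\log n$ | $2^{-\Omega(k)}$ |
| Bourgain [Bou05] | both $(1/2-\gamma_0)n$, for a small $\gamma_0>0$ | $2^{-\Omega(n)}$ |
| Lewko [Lew19] | both $(4/9+\gamma)n$ | $2^{-\Omega(n)}$ |
| Chattopadhyay–Zuckerman [CZ19] | both $\operatorname{polylog} n$ | $n^{-\Omega(1)}$ |
| Li [Li23] | both $O(\log n)$ | constant |
| **This paper** | **both $\delta n$, for any $\delta>0$** | $2^{-\Omega(n)}$ |

For two sources of rate below $4/9$, even error $n^{-\omega(1)}$ was open. Low error at small rates was known with a third source [Li15]. It was also known conditionally, from the Paley graph conjecture or from affine or non-malleable extractors with parameters not yet achieved [BZ11, BCDLT18].

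### The new result

Write $\|\cdot-\cdot\|$ for statistical distance and $U$ for an independent uniform variable.

**Theorem 1.** There is an absolute constant $C$ with the following property. Let $0<\eta\le\delta\le 1/2$ be reciprocals of integers, and suppose
$$m:=\big\lfloor \eta^{\,\delta^{-C}}\,n\big\rfloor\ge1 .$$
There is a function $\mathrm{Ext}:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}^m$, uniformly computable in deterministic time $n^{O(1)}$, such that all independent $X,Y$ with $H_\infty(X)\ge\eta n$ and $H_\infty(Y)\ge\delta n$ satisfy
$$\|(\mathrm{Ext}(X,Y),X)-(U,X)\|\le2^{-m},\qquad \|(\mathrm{Ext}(X,Y),Y)-(U,Y)\|\le2^{-m}.$$

This gives three regimes.

1. For any two constant rates, $m=\Omega(n)$. The output length and the error exponent are optimal up to constant factors.
2. For an absolute constant $\gamma>0$, both entropies can be $n/(\log n)^\gamma$, with $m=n^{1-o(1)}$.
3. For every constant $\delta$ there is $\gamma>0$ such that entropies $n^{1-\gamma}$ and $\delta n$ suffice, with $m\ge n^{0.99}$.

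Section 6 gives the application to privacy amplification.

### The idea

Cut $y$ into $D=O(1/\delta)$ blocks. For some unknown $g$, the source has entropy before, inside, and after block $g$. We build one candidate extractor for each guess $j$ and add the candidates. The difficulty is that wrong guesses may cancel the right one.

Guesses $j<g$ can be handled by conditioning. Guesses $j>g$ cannot, because fixing their seeds may fix all of $y$. Instead, we arrange that for every $y$ their sum, as a function of $x$, lies in one fixed vector space $V_{g+1}$ of bounded dimension over a large field. We then make candidate $g$ uncorrelated with **every function in that space simultaneously**.

The space is too large for a union bound. Lemma 4 instead takes many independent copies of $X$ and conditions on a single sum, which eliminates the whole space at once. This hierarchy of function spaces is the new ingredient.

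Several other ingredients are borrowed:

- Guessing a block structure and somewhere condensing come from [BKSSW10, Zuc07].
- The hash functions are variants of standard small-bias generators [NN93, AGHP92].
- The moment argument in Step 1 below is Raz's [Raz05].
- Alternating extraction with graded lengths follows [DP07, DW09, Coh15].
- Lemma 4 is related in spirit to the connection between small bias and rigidity [AC15].

Beyond textbook facts, Theorem 1 uses two published results: the incidence theorem stated below, and deterministic polynomial-time construction of finite field extensions in characteristic two [Sho90].

## 2. Tools

All characters are additive characters of vector spaces over $\mathbb F_2$, so they take values $\pm1$. Fourier inversion gives
$$\|R-U\|\le\sum_{\chi\ne1}|\mathbb E\,\chi(R)|. \tag{1}$$

### 2.1 A somewhere condenser

**Incidence theorem** (Bourgain–Katz–Tao and Bourgain–Glibichuk–Konyagin; see [Zuc07] for this form). There are absolute constants $C_0$ and $\alpha\in(0,1)$ such that the following holds. If $p$ is prime, $\mathbb F=\mathbb F_{2^p}$ and $M\le|\mathbb F|^{1.8}$, then at most $M$ points and at most $M$ lines in $\mathbb F^2$ have at most $C_0M^{3/2-\alpha}$ incidences.

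The next lemma is Zuckerman's condenser in counting form.

**Lemma 1.** There is an absolute integer $A$ such that for every $0<\rho\le1/2$ there is $r\le\rho^{-A}$ with the following property. For all $n\ge\rho^{-A}$ there are polynomial-time maps
$$\mathrm{Con}_1,\dots,\mathrm{Con}_r:\{0,1\}^n\to\{0,1\}^{n'},\qquad \rho^An\le n'\le n,$$
such that, whenever $|\mathcal B|\le2^{0.9n'}$, fewer than $2^{\rho n}$ strings $u$ have $\mathrm{Con}_i(u)\in\mathcal B$ for all $i$.

*Proof.* Put $J=\lceil(2/\alpha)\ln(1/\rho)\rceil$ and $\theta_i=0.9(1-\alpha/2)^{J-i}$, so $\theta_0<\rho$. Let $n_0=n$, let $p_i$ be the least prime at least $n_i/3$, and let $n_{i+1}=2p_i$.

For $i\le J$ we have $\theta_in_i\ge\rho^{O(1)}n$. Taking $A$ large makes these quantities exceed any desired absolute constant. In particular, $3p_i\le(1+\alpha/10)n_i$ by the prime number theorem.

Pad an $n_i$-bit string to $(a,b,c)\in\mathbb F_{2^{p_i}}^3$. Give it two $n_{i+1}$-bit children: the point $(a,ab+c)$, and the line with slope $b$ and intercept $c$. This incident pair determines the string. If each child is restricted to a set of size at most $2^{\theta_{i+1}n_{i+1}}$, the number of possible parents is at most
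$$C_0\,2^{\theta_{i+1}\cdot 3p_i(1-2\alpha/3)}\le2^{\theta_in_i}.$$
Let the maps $\mathrm{Con}_i$ be the $r=2^J$ leaves of the resulting binary tree, with $n'=n_J$. Apply the bound from the leaves to the root. ∎

### 2.2 Polynomial hash functions

Let $K=\mathbb F_Q$, where $Q$ is a power of two. Let $K_s$ be its extension of degree $s$, identified $K$-linearly with $K^s$. For $l\le s$, let $\pi_l:K_s\to K^l$ keep the first $l$ coordinates.

For $v\in K^N$ and a seed $\omega=(\omega_0,\omega_1)\in K_s^2$, define
$$G_{s,l}(v;\omega)=\pi_l\Big(\omega_0\sum_{i=0}^{N-1}v_i\omega_1^i\Big).$$

Fix integers $\sigma,d$, and put $c=\sigma^d$ and $h=d\sigma+1$. Index the coordinates of $v\in K^c$ by $[\sigma]^d$. For a seed $\omega=(\omega_0,(\omega_{b,i})_{b\in[d],i\in[\sigma]})\in K_s^h=K^{hs}$, define
$$H_{s,l}(v;\omega)=\pi_l\Big(\omega_0\sum_{i_1,\dots,i_d}v_{i_1,\dots,i_d}\,\omega_{1,i_1}\cdots\omega_{d,i_d}\Big).$$

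**Lemma 2.**

(a) Both maps are $K$-linear in $v$. For $H$, the coefficients of this linear map are polynomials of degree at most $d+1$ in the $hs$ coordinates of the seed.

(b) For $v\ne0$ and a nontrivial character $\psi$ of $K^l$,
$$|\mathbb E_\omega\psi(G_{s,l}(v;\omega))|\le NQ^{-s},\qquad |\mathbb E_\omega\psi(H_{s,l}(v;\omega))|\le dQ^{-s}.$$

(c) Let $Y\in K^c$ and $I$ be jointly distributed, and put $\xi=\mathbb E_I\max_y\Pr[Y=y\mid I]$. Then
$$\mathbb E_\omega\|(H_{s,l}(Y;\omega),I)-(U,I)\|\le\sqrt{Q^l(\xi+dQ^{-s})}.$$

*Proof.* Part (a) holds because multiplication in $K_s$ is $K$-bilinear.

For (b), the polynomial multiplying $\omega_0$ is nonzero. By Schwartz–Zippel it vanishes with probability at most $NQ^{-s}$ or $dQ^{-s}$, respectively. When it does not vanish, the output is uniform over the choice of $\omega_0$.

Part (c) is the leftover hash lemma. Given $I$, the collision probability of the output, averaged over $\omega$, is at most $\max_y\Pr[Y=y\mid I]+dQ^{-s}+Q^{-l}$. A distribution on $K^l$ with collision probability $\zeta$ is within $\sqrt{Q^l\zeta-1}$ of uniform. Now apply Jensen's inequality. ∎

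### 2.3 Odd multiplicities

Let $\mathrm{odd}(x_1,\dots,x_q)$ be the set of values that occur an odd number of times. We use the convention $0^0=1$.

**Lemma 3.**

(a) Let $q$ be even, and let $X_1,\dots,X_q$ be independent, with all point probabilities at most $\xi$. For every set $O$,
$$\Pr[\mathrm{odd}(X_1,\dots,X_q)=O]\le(8q\xi)^{q/2}.$$

(b) If $O$ is a nonempty set of at most $q$ field elements, then $\sum_{x\in O}x^e\ne0$ for some $0\le e<q$.

*Proof.* For (a), we may assume $|O|\le q$. Call index $i$ *old* if $X_i\in O\cup\{X_1,\dots,X_{i-1}\}$. Given the past, this has probability at most $2q\xi$. On the event in question, every value outside $O$ that appears must appear at least twice, so at least $q/2$ indices are old. A union bound gives $2^q(2q\xi)^{q/2}$.

Part (b) follows from the linear independence of Vandermonde columns. ∎

## 3. Extracting against a whole space of functions

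For $x,a\in K_c$, define
$$\Phi_q(x,a)=\sum_{e=0}^{2q-1}x^ea^e\ \in K_c=K^c .$$

**Lemma 4.** Let $q$ be even, with $8q\le Q$. Let $X\in K_c$ have all point probabilities at most $Q^{-3}$. Let $V$ be a $K$-vector space of functions $K_c\to K$ with $\dim V\le q/2$. There is a function $\theta:K_c\to[0,1]$, depending only on $V$, $q$ and the distribution of $X$, with these properties.

(i) For every nonempty $\mathcal A\subseteq K_c$,
$$\mathbb E_{a\in\mathcal A}\,\theta(a)\le 2q/|\mathcal A|+Q^{-q/2}.$$

(ii) For every $a\in K_c$, every $t\ge1$, every function $f:K_c\to K$ and every nontrivial character $\chi$ of $K$,
$$\mathbb E_{\tau\in K^{ht}}\ \max_{P\in V}\Big|\mathbb E_X\,\chi\big(H_{t,1}(\Phi_q(X,a);\tau)+f(X)+P(X)\big)\Big|^{2q}\le dQ^{-t}+\theta(a).$$

The maximum is inside the expectation, so $P$ may depend on the seed $\tau$.

*Proof.* Let $\mathrm{ev}(x)\in K^{\dim V}$ list the values at $x$ of a basis of $V$. Take independent copies $X_1,\dots,X_q$ of $X$, and put
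$$\Sigma=\sum_{i=1}^q\mathrm{ev}(X_i).$$
This variable takes at most $Q^{q/2}$ values. It determines $\sum_{i\le q}P(X_i)$ for every $P\in V$.

Given $\Sigma$, draw $(X_{q+1},\dots,X_{2q})$ as an independent sample from the conditional distribution of $(X_1,\dots,X_q)$. Define
$$R(a)=\sum_{i=1}^{2q}\Phi_q(X_i,a),\qquad \theta(a)=\Pr[R(a)=0].$$

*Proof of (i).* By Lemma 3(a), each value of $\mathrm{odd}(X_1,\dots,X_q)$ has probability at most $(8qQ^{-3})^{q/2}\le Q^{-q}$. Given $\Sigma=v$, it therefore has probability at most $Q^{-q}/\Pr[\Sigma=v]$. So the two halves have the same odd set with probability at most
$$\sum_{v\in\operatorname{supp}\Sigma}\Pr[\Sigma=v]\cdot\frac{Q^{-q}}{\Pr[\Sigma=v]}\le Q^{-q/2}.$$
Otherwise $O=\mathrm{odd}(X_1,\dots,X_{2q})$ is nonempty. In characteristic two,
$$R(a)=\sum_{e<2q}\Big(\sum_{x\in O}x^e\Big)a^e.$$
By Lemma 3(b), this is a nonzero polynomial in $a$. It has fewer than $2q$ roots, which proves (i).

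*Proof of (ii).* Put $\varphi_\tau(x)=\chi\big(H_{t,1}(\Phi_q(x,a);\tau)+f(x)\big)$. For every $P\in V$,
$$\big|\mathbb E\,\varphi_\tau(X)\chi(P(X))\big|^q
=\Big|\mathbb E\Big[\chi\Big(\sum_{i\le q}P(X_i)\Big)\prod_{i\le q}\varphi_\tau(X_i)\Big]\Big|
\le\mathbb E_\Sigma\Big|\mathbb E\Big[\prod_{i\le q}\varphi_\tau(X_i)\,\Big|\,\Sigma\Big]\Big|.$$
The right side does not involve $P$. Square it, apply Cauchy–Schwarz, and use the linearity of $H$:
$$\max_{P\in V}\big|\mathbb E\,\varphi_\tau(X)\chi(P(X))\big|^{2q}
\le\mathbb E\prod_{i\le2q}\varphi_\tau(X_i)
=\mathbb E\Big[\chi\Big(\sum_{i\le2q}f(X_i)\Big)\,\chi\big(H_{t,1}(R(a);\tau)\big)\Big].$$
The distribution of $(X_1,\dots,X_{2q})$ does not depend on $\tau$, so we may average over $\tau$ inside the last expectation. Outcomes with $R(a)=0$ contribute at most $\theta(a)$. The others contribute at most $dQ^{-t}$, by Lemma 2(b). ∎

## 4. The construction

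### 4.1 Parameters

Put
$$k=\delta n/2,\qquad D=40/\delta,\qquad \kappa=k/(4D),\qquad \rho=\delta/8.$$
Take $r$, $n'$ and the maps $\mathrm{Con}_i$ from Lemma 1. Define
$$w=Dr,\qquad d=6w+6,\qquad \sigma=10^5d\,\eta^{-2}\rho^{-A},\qquad c=\sigma^d,\qquad h=d\sigma+1,$$
$$B=4c\,(2\sigma c+1)^{(d+1)^2},\qquad q_j=B^{D+1-j}\quad(1\le j\le D).$$
The parameters in these last two lines do not depend on $n$.

We have $\log q_1=O(Dd^3\log\sigma)\le\delta^{-O(1)}\log(1/\eta)$. Choose the constant $C$ in Theorem 1 so that $q_1^4\le\eta^{-\delta^{-C}}$. Then
$$1\le m\le n/q_1^4. \tag{2}$$
In particular $n\ge\rho^{-A}$, as Lemma 1 requires.

Let $\lambda=\lceil n/c\rceil$ and $Q=2^\lambda$. For $1\le\nu\le w$, put
$$s_\nu=\sigma^{3(w+\nu)},\qquad t_\nu=\sigma^{3(w+1-\nu)}.$$
Finally, put
$$s_0=\lfloor n'/(2\lambda)\rfloor,\qquad \Gamma=Q^{\,h\sum_{\nu=1}^w(s_\nu+t_\nu)}.$$

We use three numerical facts.

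**(P1)** In the chain $t_w<\dots<t_1<s_1<\dots<s_w$, the sum of all terms preceding a given term, multiplied by $h$, is at most one eighth of that term.

This holds because consecutive terms have ratio $\sigma^3$, while $h\le\sigma^2$ and $\sigma\ge16$.

**(P2)** $Q^{hs_w}\le\Gamma\le Q^c$, and each of $2^{\eta n}$, $2^\kappa$, $2^{n'}$ is at least $\Gamma^{100\sigma}$.

Indeed, $h\sum_\nu(s_\nu+t_\nu)\le2\sigma^{6w+2}\le c/\sigma^3$ and $\lambda\le2n/c$. Hence $\Gamma\le2^{n/\sigma^2}$. Each of $\eta n,\kappa,n'$ is at least $100n/\sigma$.

**(P3)** Every $q_j$ is even, and $4\sigma c\le q_j\le Q/16$.

The upper bound follows from $\lambda\ge n/c\ge q_1^3$.

These facts give $ht_\nu\le s_\nu$ and $hs_\nu\le s_0$, so the hashes below are well defined.

### 4.2 The extractor

View strings of at most $n$ bits as elements of $K_c=K^c$ by padding with zeros. Put
$$\phi(x)=(x^e)_{0\le e<2\sigma}\in K^{2\sigma c}.$$
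Split $y$ into blocks $y_1,\dots,y_D$ of fixed lengths at most $\lceil n/D\rceil$. A prefix $y_{<j}$ is padded to $n$ bits before $\mathrm{Con}_i$ is applied. An $n'$-bit string serves as a seed in $K_{s_0}^2$ through its first $2s_0\lambda$ bits.

For each $j\in[D]$ and $i\in[r]$, put $\nu=(j-1)r+i$ and compute
$$\begin{aligned}
Z_\nu&=G_{s_0,\,hs_\nu}\big(\phi(x);\ \mathrm{Con}_i(y_{<j})\big),\\
T_\nu&=H_{s_\nu,\,ht_\nu}\big(y;\ Z_\nu\big),\\
E_\nu&=H_{t_\nu,\,1}\big(\Phi_{q_j}(x,y_j);\ T_\nu\big).
\end{aligned}$$
We call $j=j(\nu)$ the *level* of $\nu$. Define
$$F(x,y)=\sum_{\nu=1}^wE_\nu(x,y)\ \in K\cong\mathbb F_2^\lambda .$$
The output $\mathrm{Ext}(x,y)$ is the first $m$ bits of $F(x,y)$.

All field elements have at most $2n$ bits. By (2), all sums and products have polynomially many terms. The running time is therefore $n^{O(1)}$, with an absolute exponent.

### 4.3 The hierarchy of function spaces

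**Lemma 5.** For each $g\in[D]$ there is a $K$-vector space $V_{g+1}$ of functions $K_c\to K$, of dimension at most $q_g/2$, such that for every $y$,
$$\sum_{\nu>gr}E_\nu(\cdot,y)\in V_{g+1}.$$

*Proof.* Put $V_{D+1}=\{0\}$. For $j\le D$, let $V_j$ be spanned by all products of

- a monomial of degree at most $(d+1)^2$ in the $2\sigma c$ coordinates of $\phi(x)$, and
- one of the $c$ coordinates of $x^e$, for some $0\le e<2q_j$.

Then $V_{j+1}\subseteq V_j$, and
$$\dim V_j\le(2\sigma c+1)^{(d+1)^2}\cdot2q_jc=Bq_j/2.$$
This gives $\dim V_{g+1}\le q_g/2$.

Fix $y$ and an index $\nu$ of level $j$, and apply Lemma 2(a) three times. First, $Z_\nu$ is linear in $\phi(x)$. Next, $T_\nu$ has degree at most $d+1$ in $\phi(x)$. Finally, $E_\nu$ is a linear combination of the coordinates of $\Phi_{q_j}(x,y_j)$, with coefficients of degree at most $(d+1)^2$ in $\phi(x)$.

Multiplication by $y_j^e$ is $K$-linear. So each coordinate of $\Phi_{q_j}(x,y_j)$ is a linear combination of coordinates of the powers $x^e$ with $e<2q_j$. Hence $E_\nu(\cdot,y)\in V_j$, and $V_j\subseteq V_{g+1}$ when $j>g$. ∎

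## 5. Analysis

### 5.1 Every large set has a useful level

Let $\mathcal Y\subseteq\{0,1\}^n$. Call a prefix of whole blocks *big* if it has at least $2^{k/4}$ completions in $\mathcal Y$. Call it *branching* if at least $2^\kappa$ of its one-block extensions are big.

**Lemma 6.** If $|\mathcal Y|\ge2^k$, then for some $g\in[D]$ there are at least $2^{k/4}$ branching prefixes with $g-1$ blocks.

*Proof.* Suppose not. Put $b=\lceil n/D\rceil\le k/20+1$, and let $N_j$ count the big prefixes with $j$ blocks. The parent of a big prefix is big, so
$$N_0=1,\qquad N_j\le2^\kappa N_{j-1}+2^{k/4+b}.$$
By induction, $N_j\le2^{k/4+b+(\kappa+1)j}$.

Every $y\in\mathcal Y$ has a shortest prefix that is not big, and this prefix extends a big prefix by one block. Therefore
$$|\mathcal Y|\le2^{b+k/4}\sum_{j<D}N_j\le2^{k/2+2b+(\kappa+1)D}\le2^{0.85k+D+2}<2^k,$$
where the last inequality follows from (2). This is a contradiction. ∎

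### 5.2 The main estimate

Put $\varepsilon=4Q^{-1/(2q_1)}$.

**Proposition 7.** Let $H_\infty(X)\ge\eta n/2$, and let $\chi$ be a nontrivial character of $K$. Then fewer than $2^k$ strings $y$ satisfy $|\mathbb E_X\chi(F(X,y))|>\varepsilon$.

*Proof.* Suppose the set $\mathcal Y$ of such strings has size at least $2^k$. We construct a distribution on $\mathcal Y$ whose average bias is at most $\varepsilon$, which is a contradiction.

**Step 1: few seeds are bad for the first hash.**

Write $G=G_{s_0,hs_w}$. Let $\psi$ be a nontrivial character of $K^{hs_w}$, and let $\omega$ be uniform in $\{0,1\}^{n'}$. Expand the moment below using independent copies $X_1,\dots,X_{2\sigma}$ of $X$. By Lemma 3(b), $\sum_i\phi(X_i)\ne0$ unless their odd set is empty. Lemmas 2(b) and 3(a) then give
$$\mathbb E_\omega\big(\mathbb E_X\psi(G(\phi(X);\omega))\big)^{2\sigma}
\le2\sigma c\,Q^{-s_0}+\big(16\sigma\,2^{-\eta n/2}\big)^\sigma
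\le\Gamma^2\,2^{-n'/2}.$$
For the last inequality, the first summand is at most $\tfrac12Q^22^{-n'/2}$, and the second is at most $2^{-\eta n\sigma/4}\le2^{-n}$.

Let $\mathcal B$ be the set of seeds for which some nontrivial $\psi$ has absolute bias above $\Gamma^{-2}$. There are at most $\Gamma$ characters. By Markov's inequality and (P2), the density of $\mathcal B$ is at most
$$\Gamma^{4\sigma+3}\,2^{-n'/2}\le2^{-n'/10}.$$
For $\omega\notin\mathcal B$, inequality (1) shows that $G(\phi(X);\omega)$ is within $1/\Gamma\le1/Q$ of uniform. The same holds for each of its prefixes.

**Step 2: choose a prefix of $y$.**

Take $g$ from Lemma 6. There are at least $2^{k/4}=2^{\rho n}$ branching prefixes with $g-1$ blocks. By Lemma 1, one of them, say $u$, has $\mathrm{Con}_i(u)\notin\mathcal B$ for some $i$. Put $\mu=(g-1)r+i$.

Let $\mathcal A$ be the set of blocks $a$ for which $(u,a)$ is big, so $|\mathcal A|\ge2^\kappa$. Define $Y$, independently of $X$, as follows: set $Y_{<g}=u$, choose $Y_g$ uniformly from $\mathcal A$, and choose a uniform completion in $\mathcal Y$.

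Since $Y_{<g}$ is fixed, the tuple
$$Z=(Z_1,\dots,Z_{gr})$$
is a function of $X$ alone, and is therefore independent of $Y$. It takes at most $\Gamma$ values. By Step 1,
$$\|Z_\mu-U\|\le1/Q. \tag{3}$$

**Step 3: $T_\mu$ is nearly uniform given $Y_g$ and $T_{<\mu}$.**

For fixed seeds $z_\nu$, write $T^z_\nu=H_{s_\nu,ht_\nu}(Y;z_\nu)$, which is a function of $Y$. Define
$$\Delta(z_{<\mu},z_\mu)=\big\|(Y_g,T^z_{<\mu},T^z_\mu)-(Y_g,T^z_{<\mu},U)\big\|.$$

Fix $z_{<\mu}$ and put $I=(Y_g,T^z_{<\mu})$. Given $Y_g$, every value of $Y$ has probability at most $2^{-k/4}$. The tuple $T^z_{<\mu}$ takes at most $\Gamma$ values. Hence
$$\mathbb E_I\max_y\Pr[Y=y\mid I]\le\Gamma\,2^{-k/4}\le\Gamma^{-1}\le Q^{-s_\mu}.$$
Since $d+1\le Q$, Lemma 2(c) gives, for uniform $z_\mu$,
$$\mathbb E_{z_\mu}\Delta(z_{<\mu},z_\mu)\le Q^{(ht_\mu+1-s_\mu)/2}.$$
Sum this over all $Q^{h\sum_{1\le\nu<\mu}s_\nu}$ values of $z_{<\mu}$. By (P1),
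$$\mathbb E_{z_\mu}\max_{z_{<\mu}}\Delta(z_{<\mu},z_\mu)\le Q^{s_\mu/8+1/2-s_\mu/2}\le1/Q.$$
The maximum is a $[0,1]$-valued function of $z_\mu$ alone. So (3) yields
$$\mathbb E_Z\,\Delta(Z_{<\mu},Z_\mu)\le2/Q. \tag{4}$$

**Step 4: the other terms cannot cancel $E_\mu$.**

For $a\in\mathcal A$ and fixed seeds $\tau=(\tau_1,\dots,\tau_{gr})$, set $(y_1,\dots,y_g)=(u,a)$ and define
$$F_{a,\tau}(x)=\sum_{\nu\le gr}H_{t_\nu,1}\big(\Phi_{q_{j(\nu)}}(x,y_{j(\nu)});\ \tau_\nu\big).$$
For $z$ in the support of $Z$, let $X_z$ be $X$ conditioned on $Z=z$. Put
$$\beta_z(a,\tau_{<\mu},\tau_\mu)=\max_{\tau_{\mu+1},\dots,\tau_{gr}}\ \max_{P\in V_{g+1}}\big|\mathbb E\,\chi\big(F_{a,\tau}(X_z)+P(X_z)\big)\big|.$$

Fix $z$ and a value $y$ of $Y$. On the support of $X_z$, the seeds $T_1,\dots,T_{gr}$ are constant. So the terms of level at most $g$ sum to $F_{y_g,T^z}$. By Lemma 5, the remaining terms sum to a member of $V_{g+1}$. Since $Z$ and $Y$ are independent,
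$$\mathbb E_Y\big|\mathbb E_X\chi(F(X,Y))\big|\le\mathbb E_{z\sim Z}\,\mathbb E_Y\,\beta_z(Y_g,T^z_{<\mu},T^z_\mu).$$
As $0\le\beta_z\le1$, inequality (4) lets us replace $T^z_\mu$ by a uniform seed:
$$\mathbb E_Y\big|\mathbb E_X\chi(F(X,Y))\big|\le\frac2Q+\mathbb E_{z\sim Z}\,\mathbb E_{Y,U}\,\beta_z(Y_g,T^z_{<\mu},U). \tag{5}$$

Call $z$ *typical* if $\Pr[Z=z]\ge\Gamma^{-2}$. The other values have total probability at most $1/\Gamma\le1/Q$. For typical $z$, every point probability of $X_z$ is at most $\Gamma^22^{-\eta n/2}\le Q^{-3}$.

Fix a typical $z$. Apply Lemma 4 to $X_z$, with $V=V_{g+1}$ and $q=q_g$, and call the resulting function $\theta_z$. Part (i), with (P2) and (P3), gives
$$\mathbb E\,\theta_z(Y_g)\le2q\,2^{-\kappa}+Q^{-q/2}\le2/\Gamma\le2Q^{-t_\mu}.$$

Once $a$ and all seeds other than $\tau_\mu$ are fixed, the terms of $F_{a,\tau}$ with $\nu\ne\mu$ form a fixed function $f(x)$. Thus part (ii) applies. By (P1), there are at most $Q^{t_\mu/8}$ choices of $(\tau_{\mu+1},\dots,\tau_{gr})$. Bounding the maximum over these choices by a sum gives, for all $a$ and $\tau_{<\mu}$,
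$$\mathbb E_U\,\beta_z(a,\tau_{<\mu},U)^{2q}\le Q^{t_\mu/8}\big(dQ^{-t_\mu}+\theta_z(a)\big).$$
Averaging over $Y$,
$$\mathbb E_{Y,U}\,\beta_z(Y_g,T^z_{<\mu},U)^{2q}\le(d+2)\,Q^{-7t_\mu/8}\le1/Q.$$
By Jensen's inequality, the corresponding first moment is at most $Q^{-1/(2q)}$.

Substituting into (5), and including the atypical values of $z$, we obtain
$$\mathbb E_Y\big|\mathbb E_X\chi(F(X,Y))\big|\le3/Q+Q^{-1/(2q_g)}\le\varepsilon.$$
But $Y$ is supported on $\mathcal Y$, where every bias exceeds $\varepsilon$. This is the required contradiction. ∎

### 5.3 Proof of Theorem 1

Let $H_\infty(Y)\ge\delta n$, and let $\chi$ be nontrivial. By (P2), $2^{-\delta n/2}\le2^{-\eta n/2}\le\varepsilon$. Proposition 7 therefore gives, for every independent $X'$ of min-entropy at least $\eta n/2$,
$$\mathbb E_Y\big|\mathbb E_{X'}\chi(F(X',Y))\big|\le\varepsilon+2^{k-\delta n}\le2\varepsilon. \tag{6}$$

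It follows that fewer than $2^{\eta n/2}$ strings $x$ satisfy $\mathbb E_Y\chi(F(x,Y))>2\varepsilon$, since otherwise the uniform distribution on them would violate (6). The same holds for bias below $-2\varepsilon$. So if $H_\infty(X)\ge\eta n$,
$$\mathbb E_X\big|\mathbb E_Y\chi(F(X,Y))\big|\le2\varepsilon+2\cdot2^{-\eta n/2}\le4\varepsilon. \tag{7}$$

Every nontrivial character of the $m$ output bits is a nontrivial character of $K$. Apply (1) after fixing either source, and use (6) or (7). Both distances in the theorem are then at most
$$2^m\cdot4\varepsilon=2^{\,m+4-\lambda/(2q_1)}.$$
Finally, (2) gives $\lambda/(2q_1)\ge n/(2q_1^2)\ge mq_1^2/2\ge2m+4$. Both distances are at most $2^{-m}$. ∎

## 6. Privacy amplification with weak local randomness

We use the standard definition. A protocol has error $\epsilon$ if:

- the parties output the same key when Eve is passive;
- they accept different keys with probability at most $\epsilon$; and
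- each party's output, jointly with Eve's view, is $\epsilon$-close to the distribution in which an accepted key is replaced by a uniform one.

Li [Li23], instantiating the protocol of Dodis and Wichs [DW09], proved the following for uniform local randomness. If the shared $n$-bit secret has min-entropy at least a sufficiently large constant times $\ell+\log n$, there is an explicit two-round protocol with error $2^{-\ell}$. Its entropy loss, communication and local randomness are all $O(\ell+\log n)$.

**Corollary 8.** Let $n,\eta,\delta,m$ be as in Theorem 1. Suppose Alice and Bob share an $n$-bit source $W$ of min-entropy at least $\eta n$. Suppose their only local randomness consists of $n$-bit sources $Y_A,Y_B$ of min-entropy at least $\delta n$, and that the three sources are independent. There is an absolute constant $C'$ such that, whenever $C'(\ell+\log n)\le m$, there is an explicit two-round protocol with error $2^{-\ell}$ whose entropy loss and communication are $O(\ell+\log n)$.

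*Proof.* The parties privately compute $S_A=\mathrm{Ext}(W,Y_A)$ and $S_B=\mathrm{Ext}(W,Y_B)$. These strings are independent given $W$, so Theorem 1 gives
$$\|(S_A,S_B,W)-(U,U',W)\|\le2^{1-m}.$$
They run the protocol above with error $2^{-\ell-1}$, using $S_A$ and $S_B$ as their coins. For each strategy of Eve, the whole execution is a function of $(S_A,S_B,W)$. Each error therefore increases by at most $2^{2-m}\le2^{-\ell-1}$. ∎

For arbitrary constant rates, this gives two rounds and security parameter $\Omega(n)$. The source paper obtains $\Theta(\log n)$ rounds and security parameter $\Omega(\log n)$ in that setting. Its open problem of achieving security polynomial in the shared entropy is answered whenever that entropy is at least $n^{1-\gamma(\delta)}$.

**What is not proved.** The construction does not reach polylogarithmic entropy, and Corollary 8 does not cover shared secrets with so little entropy. The dimension of $V_j$ changes by a factor of about $B$ at each of $\Theta(1/\delta)$ levels. This limits the balanced case to entropy $n/(\log n)^{\gamma}$ and makes the constants impractical.
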